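\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\rr}{\operatorname{RR}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\id}{\mathrm{id}}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\no}{\par\medskip\refstepcounter{para}\noindent\thepara\ }
\newenvironment{stmt}[1]{\noindent{\sc #1:}\ \itshape}{\par\smallskip}
\newenvironment{pf}{\par\noindent{\sc Proof:}\ }{\hfill$\square$\par}

\begin{document}

\title[Stable rank of tensor products]{On the stable rank of tensor products of simple $C^*$-algebras}
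\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We show that the tensor product of two simple, unital, infinite-dimensional AH algebras can have any stable rank. In particular, a simple, nuclear, stably finite $C^*$-algebra which is not tensorially prime need not have stable rank one. On the other hand, if $A$ and $B$ are simple, unital and infinite-dimensional, $A$ has finite stable rank and $B$ is approximately subhomogeneous, then $A\otimes B$ has stable rank one; no nuclearity of $A$ and no bound on the dimension growth of $B$ is needed. As a consequence, we determine all triples $(\sr A,\sr B,\sr(A\otimes B))$ and all sequences $(\sr(A^{\otimes k}))_{k}$ which occur for simple, unital, infinite-dimensional ASH algebras.
\end{abstract}

\maketitle

\section{Introduction}

Taking tensor products tends to improve simple $C^*$-algebras. By a theorem of Kirchberg, the minimal tensor product of two simple non-elementary exact $C^*$-algebras is either purely infinite or stably finite (cf.\ \cite{R3}, Theorem 4.1.10). R{\o}rdam has shown that, in the unital case, the second alternative can be strengthened to stable rank one if one factor is a UHF algebra (\cite{R1}) or the Jiang--Su algebra $\Zh$ (\cite{R4}). Simple algebras in general behave quite differently: Villadsen has constructed simple approximately homogeneous (AH) algebras of every stable rank (\cite{V}).

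This raises the question whether every stably finite tensor product of two simple non-elementary $C^*$-algebras has stable rank one. A related question goes back to Rieffel (\cite{Rf}, Section 7), who asked for a bound on $\sr(A\otimes B)$ in terms of $\sr A$ and $\sr B$. Without nuclearity there is no such bound, even for simple algebras of stable rank one; this is an outcome of the recent solution of the quasitrace problem (\cite{OA}; \cite{Fu}, Remark 9.7). The counterexamples arising in this way are infinite, so they have no bearing on the first question.

In the nuclear case, Toms has exhibited simple algebras whose tensor powers are not $\Zh$-stable (\cite{T1}), and Robert and R{\o}rdam have found infinite tensor products of simple algebras with poor divisibility properties (\cite{RR}). Failure of $\Zh$-stability, however, is compatible with stable rank one. The best positive result is due to Fu (\cite{Fu}): if $A$ and $B$ are simple and non-elementary, $A$ is separable and nuclear with stable rank one, and $B$ is stably finite, then $A\otimes B$ has stable rank one. As far as we know, it has remained open whether the hypothesis on the stable rank of $A$ can be dropped.

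Here we show that it cannot, and that stably finite nuclear tensor products take every value of the stable rank (Theorem \ref{examples}). We also show that, when the second factor is approximately subhomogeneous (ASH), the first factor only needs to have \emph{finite} stable rank for the product to have stable rank one (Theorem \ref{positive}). The two results fit together exactly. For simple, unital, infinite-dimensional ASH algebras, the product has stable rank one unless both factors have infinite stable rank, and in the remaining case every value occurs. This settles both of the above questions for this class.

The examples are Villadsen's algebras from \cite{V}, and the lower bound is his Euler class argument. As in \cite{T1} and \cite{RR}, the dimensions are made to grow fast enough for the obstruction to survive in a tensor product; we balance them so that the lower bound meets the upper bound given by general position. The positive result has two ingredients. The first is a general position lemma for matrices over $C(Y)\otimes A$ which does not depend on the dimension of $Y$. It refines the estimate $\sr(C([0,1])\otimes A)\le\sr A+1$ of \cite{NOP}, using shifted grids as in \cite{Os} and Vandermonde vectors as in Reed--Solomon erasure codes. The second is an elimination procedure, in the spirit of Warfield's cancellation theorem (\cite{Wa}) and of R{\o}rdam's treatment of zero divisors (\cite{R1}), which builds an invertible element one small piece at a time.

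All tensor products of $C^*$-algebras are minimal.

\section{Stable rank and ample elements}

This section fixes notation and gives a criterion for a simple $C^*$-algebra to have stable rank one.

\no\label{basics}
Let $D$ be a unital $C^*$-algebra. We write $M_{M,N}(D)$ for the $M\times N$ matrices over $D$, and $(x;y)$ for the matrix obtained by placing $x$ above $y$. A matrix $x$ is left invertible iff $x^*x$ is invertible, and this is an open condition. If each row of a left invertible matrix is a left $D$-linear combination of the rows of $x$, then $x$ is left invertible.

The stable rank $\sr D$ is the least $n$ such that the left invertible elements are dense in $M_{n,1}(D)$ (\cite{Rf}). The real rank $\rr D$ is the least $n$ such that they are dense among the columns of $n+1$ self-adjoint elements (\cite{BP}). If there is no such $n$, the rank is infinite.

An infinite simple unital $C^*$-algebra contains two isometries with orthogonal ranges (\cite{C}), and so has infinite stable rank (\cite{Rf}, Proposition 6.5). Hence, in a simple unital $C^*$-algebra of finite stable rank, left invertible elements are invertible.

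\no\label{rectangular}
The following is well known (cf.\ \cite{Rf}, Section 6); we recall the argument.

\begin{stmt}{Lemma}
If $\sr D\le n$, then the left invertible elements are dense in $M_{N+n-1,N}(D)$ for every $N\geq 1$.
\end{stmt}

\begin{pf}
For $N=1$ this is the definition. For $N\ge2$, perturb the given matrix $x$ so that the first $n$ entries of its first column form a left invertible column. There are at least $n+1$ rows, so row operations yield an invertible $g$ with $gx=\left(\begin{smallmatrix}1&*\\0&x'\end{smallmatrix}\right)$. By induction, arbitrarily small perturbations of $x'$ are left invertible.
\end{pf}

\no\label{cuntz}
We write $\precsim$ for Cuntz subequivalence, and $\Her(a)$ for the hereditary subalgebra generated by $a\geq 0$. The following standard facts will be used.
\begin{itemize}
\item[(i)] If $a\precsim b$ and $\varepsilon>0$, then $(a-\varepsilon)_+=r^*br$ for some $r$. If $\|a-b\|<\varepsilon$, then $(a-\varepsilon)_+\precsim b$ (\cite{R2}, Section 2).
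\item[(ii)] (Glimm's lemma; cf.\ \cite{RR}, Proposition 3.10.) Let $D$ be simple, unital and infinite-dimensional. For $0\ne a\in D_+$ and $d\in\N$ there is a completely positive order zero map $M_d\to\Her(a)$ of norm one. In particular, $\Her(a)$ contains $d$ nonzero, pairwise orthogonal, equivalent positive elements. By functional calculus there are also $r_1,\dots,r_d\in D$ and $0\neq c\in D_+$ with
\begin{equation}\label{glimm}
c\,r_l^*r_{l'}=\delta_{l,l'}\,c\qquad(1\le l,l'\le d).
\end{equation}
\item[(iii)] (Kirchberg's slice lemma; \cite{R3}, Lemma 4.1.9.) If $0\ne e\in(A\otimes B)_+$, then $a\otimes b\precsim e$ for some nonzero $a\in A_+$ and $b\in B_+$.
\end{itemize}

\no\label{ample}
\begin{stmt}{Definition}
A positive element $e$ of a unital $C^*$-algebra $D$ is ample in $D$ if the pairs $(x,y)$ for which $(x;ey)$ is left invertible are dense in $D\times D$.
\end{stmt}

\begin{stmt}{Lemma}
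Let $e_0,e_1\in D_+$ satisfy $e_0\precsim e_1$. If $(e_0-\varepsilon)_+$ is ample for some $\varepsilon>0$, then so is $e_1$.
\end{stmt}

\begin{pf}
Put $e=(e_0-\varepsilon)_+$. By \ref{cuntz}(i) and functional calculus there is $r\in D$ with $e\,r^*e_1r=e$. Given $x,y\in D$, there are arbitrarily small $\delta_1,\delta_2$ such that $(x+\delta_1;e(r^*e_1y+\delta_2))$ is left invertible. The second entry equals $er^*e_1(y+r\delta_2)$, so $(x+\delta_1;e_1(y+r\delta_2))$ is left invertible.
\end{pf}

\no\label{criterion}
\begin{stmt}{Proposition}
Let $D$ be a simple, unital, infinite-dimensional $C^*$-algebra in which every nonzero positive element is ample. Then $\sr D=1$.
\end{stmt}

\begin{pf}
The unit is ample, so $\sr D\le2$. By \ref{basics}, a non-invertible element $x$ therefore has $0$ in the spectrum of $|x|$. Multiplying $x$ on the right by a function of $|x|$, we see that $x$ is a limit of elements $x_0$ such that $x_0h=0$ for some nonzero $h\in D_+$. It suffices to show that every such $x_0$ lies in $\overline{\GL(D)}$.

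Write $a\lhd b$ if $ba=a$. The algebra $\Her(h)$ contains a positive element with two distinct nonzero points in its spectrum. Functional calculus thus gives commuting nonzero positive contractions in $\Her(h)$ with
\[
a_1\lhd f_1,\qquad a_2\lhd k\lhd f_2,\qquad f_1f_2=0,\qquad f_1,f_2\lhd e'\lhd e .
\]
Set $c=1-e$ and $c'=1-e'$. Then $x_0c=x_0$ and $c'c=c$, and both $c$ and $c'$ annihilate $a_1,a_2,k,f_1,f_2$. Consider the closed set
\[
\Gh:=\{z\in D\mid zc\in\overline{\GL(D)\,c}\,\}.
\]
Since $c$ is a limit of invertible elements, it is enough to prove that $x_0\in\Gh$. Call $r\in D$ \emph{small} if $kr=r$ and $rf_1=rf_2=0$. We claim that
\begin{equation}\label{claim}
1+dr\in\Gh\qquad\text{for all }d\in D\text{ and all small }r.
\end{equation}

Since $a_1$ is ample, there are arbitrarily small $\delta_1,\delta_2$ such that $(1+rd+\delta_1;a_1(d+\delta_2))$ is left invertible. Put
\[
d':=(d+f_1\delta_2)(1+\delta_1)^{-1},
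\]
which is arbitrarily close to $d$. Multiplying the above column on the right by $(1+\delta_1)^{-1}$, and using $rf_1=0$ and $a_1f_1=a_1$, we obtain the column $(1+rd';a_1d')$. Hence there are $\lambda,\mu\in D$ with $\lambda(1+rd')+\mu a_1d'=1$. Set
\[
x':=1+d'r,\qquad z:=\lambda r+\mu a_1,\qquad w:=f_2(k-d'),\qquad v:=(1-f_2)d'.
\]
Then $zx'=r+\mu a_1$, whence $zx'c=rc$. Moreover, $zw=0$, $kv=0$ and $r^2=rf_2kr=0$, so the elements $1+wz$, $1-vk$ and $1+r$ are invertible. We compute
\[
(1+wz)\,x'c=(1+d'r+wr)\,c=(1+r+vr)\,c
\]
and, using $kr=r$ and $kc=0$,
\[
(1-vk)(1+r+vr)\,c=(1+r-vk)\,c=(1+r)\,c .
\]
Thus $x'c\in\GL(D)c$. Letting $d'$ tend to $d$ proves (\ref{claim}).

If $g$ is invertible and $r$ is small, then $g+dr=g(1+g^{-1}dr)\in\Gh$ by (\ref{claim}). Approximating $zc$ by $gc$, we conclude that $z+dr\in\Gh$ whenever $z\in\Gh$, $d\in D$ and $r$ is small.

By simplicity, $1=\sum_{i=1}^m s_i^*a_2s_i$ for suitable $s_i\in D$. The elements $r_i:=a_2s_ic'$ are small. Applying the previous paragraph $m$ times shows that
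\[
x_1:=1+\sum_{i=1}^m(x_0-1)s_i^*r_i=1+(x_0-1)c'
\]
belongs to $\Gh$. Since $x_1c=x_0c$, so does $x_0$.
\end{pf}

\section{General position and subhomogeneous algebras}

For matrices over $C(Y)\otimes A$, the usual general position argument requires additional rows, their number growing with the dimension of $Y$. We show that, for simple $A$, all of these fit into a single row.

\no\label{cube}
In the first step the additional rows are still present, but they are only seen through a prescribed full element $c$.

\begin{stmt}{Lemma}
Let $A$ be unital with $\sr A\le n$, and let $c\in A_+$ generate $A$ as an ideal. Let $d,N\geq 1$, and put $M=N+n-1$ and $Y=[0,1]^d$. Then the pairs $(x,w)$ for which $(x;cw)$ is left invertible are dense in
\[
C(Y,M_{M,N}(A))\times C(Y,M_{d,N}(A)).
\]
\end{stmt}

\begin{pf}
Write $1_M=\sum_{j=1}^m\sigma_jc\tau_j$ with $\sigma_j\in M_{M,1}(A)$ and $\tau_j\in M_{1,M}(A)$. Put $J=\{1,\dots,m+d\}$, and set $\sigma_j=0$ for $j>m$. Let $\kappa_j\in M_{d,1}(\C)$ be the column with entries $1,j,\dots,j^{d-1}$; any $d$ of the $\kappa_j$ are linearly independent. Define
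\[
\Phi:M_{1,N}(A)^J\to M_{M,N}(A)\times M_{d,N}(A),\qquad
\Phi(\xi)=\Big(\sum_j\sigma_jc\,\xi_j,\ \sum_j\kappa_j\xi_j\Big).
\]
This map has a bounded linear right inverse: given $(x,w)$, take $\xi_j=\tau_jx$ for $j\le m$, and solve for the remaining $\xi_j$ in the basis $\kappa_{m+1},\dots,\kappa_{m+d}$.

For $S\subset J$ with $|S|\le d$, choose rows $\kappa_i^S\in M_{1,d}(\C)$, $i\in S$, such that $\kappa^S_i\kappa_j=\delta_{i,j}$ for $i,j\in S$. Put
\[
T_S(x,w):=x-\sum_{i\in S}\sigma_i\,\kappa_i^S\,cw\in M_{M,N}(A).
\]
We record two properties of this map.
\begin{itemize}
\item[a)] If $T_S(x,w)$ is left invertible, then so is $(x;cw)$.
\item[b)] $T_S\Phi(\xi)$ does not depend on $(\xi_j)_{j\in S}$. As a function of $(\xi_j)_{j\notin S}$, it is a bounded linear surjection onto $M_{M,N}(A)$.
\end{itemize}
Property a) and the first part of b) are immediate from the definitions. The second part of b) follows because $\Phi$ and $T_S$ are surjective.

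Now let $(x,w)$ be given, and write $(x(y),w(y))=\Phi(\xi(y))$ with $\xi$ continuous. Let $\delta>0$. Choose pairwise disjoint open sets $W_j\subset[0,1]$, $j\in J$, each meeting every subinterval of length $\delta$. For every $j$ there is a finite partition of unity on $[0,1]$ whose members have supports of diameter at most $3\delta$ and take only the values $0$ and $1$ outside $W_j$. Taking products over the $d$ coordinates gives a finite partition of unity $(h_{j,q})_q$ on $Y$. For $y\in Y$ let
\[
S(y):=\{j\in J\mid\text{some coordinate of $y$ lies in }W_j\}.
\]
Then $|S(y)|\le d$, and for $j\notin S(y)$ exactly one of the numbers $h_{j,q}(y)$ is nonzero.

If $\delta$ is small, we can choose $\xi_{j,q}\in M_{1,N}(A)$ such that the functions
\[
\xi_j':=\sum_qh_{j,q}\,\xi_{j,q}
\]
are as close as we like to the $\xi_j$. For every $S\subset J$ with $|S|\le d$ and every choice of indices $(q_j)_{j\notin S}$, consider the condition that
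\[
T_S\Phi\big((\xi_{j,q_j})_{j\notin S}\big)\text{ is left invertible.}
\]
By b), the open mapping theorem and Lemma \ref{rectangular}, this is an open and dense condition on the finite family $(\xi_{j,q})_{j,q}$. There are finitely many such conditions, so after an arbitrarily small perturbation all of them hold.

Set $(x',w'):=\Phi(\xi')$. For every $y\in Y$, the matrix $T_{S(y)}(x'(y),w'(y))$ is one of those just made left invertible. By a), $(x'(y);cw'(y))$ is left invertible for all $y$, and hence so is $(x';cw')$.
\end{pf}

\no\label{dimfree}
\begin{stmt}{Lemma}
Let $A$ be simple, unital and infinite-dimensional with $\sr A\le n$. For every compact Hausdorff space $Y$ and every $N\geq 1$, the left invertible elements are dense in $C(Y,M_{N+n,N}(A))$.
\end{stmt}

\begin{pf}
Any element is approximated by one of the form $\sum_{i=1}^dh_iz_i$, with $z_i$ constant and $h_i:Y\to[0,1]$ continuous. Such an element factors through $[0,1]^d$, so we may assume that $Y=[0,1]^d$.

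Choose $r_1,\dots,r_d$ and $c$ as in (\ref{glimm}). Write the given matrix as $(x;v)$, where $v$ is its last row, and let $w$ be the matrix with rows $w_l:=r_l^*v$. By Lemma \ref{cube} there is a pair $(x',w')$, arbitrarily close to $(x,w)$, such that $(x';cw')$ is left invertible. Put
\[
v':=v+\sum_{l=1}^dr_l(w_l'-w_l).
\]
Then $c\,r_l^*v'=c\,w_l'$ for all $l$ by (\ref{glimm}), so $(x';v')$ is left invertible.
\end{pf}

\no\label{subhom}
\begin{stmt}{Lemma}
Let $A$ be as in Lemma \ref{dimfree}, and let $S$ be a unital subhomogeneous $C^*$-algebra. Suppose that $b\in S_+$ satisfies $\rank\pi(b)\ge n$ for every irreducible representation $\pi$ of $S$. Then $1\otimes b$ is ample in $A\otimes S$.
\end{stmt}

\begin{pf}
We abbreviate $1\otimes b$ to $b$. First suppose that $S=C(F,M_N)$, and that there is $V'\in C(F,M_{N,n})$ such that $V:=bV'$ satisfies $V^*V=1$. Given $x,y\in C(F,M_N(A))$, Lemma \ref{dimfree} provides arbitrarily small $\delta_1,\delta_2$ such that $(x+\delta_1;V^*y+\delta_2)$ is left invertible. Since
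\[
V^*y+\delta_2=(V')^*\,b\,(y+V\delta_2),
\]
the matrix $(x+\delta_1;b(y+V\delta_2))$ is left invertible. This settles the special case.

Next, suppose that the assertion holds for some quotient $S'$ of $S$ and the image of $b$. Quotient maps are open, so the pairs $(x,y)$ in $A\otimes S$ for which $(x;by)$ has left invertible image over $A\otimes S'$ form an open dense set.

For the general case we use induction on the maximal dimension $N$ of an irreducible representation of $S$. Let $I$ be the intersection of the kernels of the irreducible representations of dimension less than $N$, with $I=S$ if there are none. By Fell's theorem (\cite{Fe}), $I$ is the algebra of sections vanishing at infinity of a locally trivial $M_N$-bundle over the locally compact Hausdorff space $\Prim I$.

Let $(x,y)$ be given and put $z=(x;by)$. By induction and the preceding paragraph, we may assume that $z$ is left invertible modulo $A\otimes I$. Then $(\gamma-z^*z)_+\in A\otimes I$ for some $\gamma>0$. Hence there is a compact set $K\subset\Prim I$ such that
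\[
(\id\otimes\pi)(z^*z)\ge\gamma/2
\]
for every irreducible representation $\pi$ of $S$ which does not belong to $K$. Consequently, for all pairs sufficiently close to $(x,y)$, the corresponding column is left invertible at all these $\pi$.

Each point of $K$ has a compact neighbourhood $F$ over which the bundle is trivial, so that restriction to $F$ maps $S$ onto $C(F,M_N)$. After shrinking $F$, there is $V'$ as in the special case: choose a constant $V_0$ such that $bV_0$ has rank $n$ on $F$, and take $V'=V_0(V_0^*b^2V_0)^{-1/2}$. Cover $K$ by finitely many such sets $F$. Intersecting the corresponding open dense sets, we find $(x',y')$ arbitrarily close to $(x,y)$ such that $(\id\otimes\pi)(x';by')$ is left invertible for every irreducible $\pi$.

As $S$ is subhomogeneous, every irreducible representation of $A\otimes S$ factors through some $\id\otimes\pi$. Therefore $(x';by')$ is left invertible.
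\end{pf}

\section{Villadsen algebras and Euler classes}

We now recall Villadsen's construction, and put his estimates in a form which applies to tensor products. Cohomology is taken with rational coefficients.

\no\label{towers}
For a Hermitian vector bundle $E$, let $\End(E)$ be the $C^*$-algebra of its continuous endomorphisms. By a \emph{tower} we mean an inductive system $D_t=\End(E_t)$, $t\ge0$, of the following form:
\begin{itemize}
\item[(i)] $E_t$ is a bundle of rank $N_t$ over $X_t=Y_1\times\dots\times Y_t$, where the $Y_t$ are closed connected smooth manifolds and $X_0$ is a point.
\item[(ii)] $E_t=E_{t-1}\oplus Q_t$, where pullbacks along coordinate projections are suppressed.
\item[(iii)] The connecting maps are unital and of the form $f\mapsto f\oplus\psi_t(f)$ with respect to this decomposition.
\end{itemize}
The restriction of $Q_t$ to a fibre $\{x\}\times Y_t$ does not depend on $x\in X_{t-1}$ up to isomorphism; we denote it by $\bar Q_t$.

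\no\label{bounds}
\begin{stmt}{Lemma}
(cf.\ \cite{V}) Let $D$ be the limit of a tower, and let $n\ge1$.
\begin{itemize}
\item[(i)] If $\dim X_t\le2nN_t$ for infinitely many $t$, then $\sr D\le n+1$.
\item[(ii)] Suppose there is $s$ such that $\dim X_s\ge2nN_s$ and such that the Euler class $e(\bar Q_t^{\oplus n})$ is nonzero for all $t>s$. Then $\sr D\ge n+1$ and $\rr D\ge n$.
\end{itemize}
\end{stmt}

\begin{pf}
(i) The non-injective maps $\C^{N}\to\C^{(n+1)N}$ form a finite union of submanifolds of real codimension at least $2(nN+1)$. By transversality, $\sr D_t\le n+1$ whenever $\dim X_t\le 2nN_t$. The bound passes to the limit.

(ii) Put $N=N_s$ and $W=(\C^N)^n$, and let $\xi\in\C^N$ be a unit vector. Embed the closed unit ball $\Omega$ of $W$ in $X_s$, and trivialize $E_s$ over $\Omega$. There is $a\in M_{n,1}(D_s)$ with
\[
a(w)\xi=w\qquad(w\in\Omega);
\]
to obtain it, define it on $\Omega$ and extend.

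Suppose that $\sr D\le n$. Then, for some $t>s$, there is a left invertible $b\in M_{n,1}(D_t)$ at distance less than $1$ from the image of $a$. Let $Z=Y_{s+1}\times\dots\times Y_t$. Since $\Omega$ is contractible, the restriction of $E_t$ to $\Omega\times Z$ is $\C^N\oplus Q$, where $Q$ is the pullback of
\[
Q_0:=(Q_{s+1}\oplus\dots\oplus Q_t)|_{\{0\}\times Z}.
\]
The section $b\xi$ of $W\oplus Q^{\oplus n}$ vanishes nowhere. By \ref{towers}(iii), it has distance less than $1$ from the section $(w,z)\mapsto(w,0)$. The linear homotopy between these two sections therefore has no zeros over $\partial\Omega\times Z$.

It follows that the Thom class of $W\oplus Q^{\oplus n}$, pulled back along $(w,z)\mapsto(w,0)$, is zero in $H^*(\Omega\times Z,\partial\Omega\times Z)$. By multiplicativity of Thom classes, this pullback is $u\times e(Q_0^{\oplus n})$, where $u$ generates $H^{\dim\Omega}(\Omega,\partial\Omega)$. Hence $e(Q_0^{\oplus n})=0$.

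On the other hand, $e(Q_0^{\oplus n})\neq0$ by induction on $t$. Indeed, write $Z=Z'\times Y_t$, and let $\gamma\in H^q(Z')$ be the nonzero Euler class from the previous stage. Then $e(Q_0^{\oplus n})$ is the product of $\gamma\times1$ with the Euler class of the restriction of $Q_t^{\oplus n}$. Its K\"unneth component in $H^q(Z')\otimes H^*(Y_t)$ is $\gamma\otimes e(\bar Q_t^{\oplus n})\ne0$. This contradiction shows that $\sr D\ge n+1$.

For the real rank, replace $W$ by the real subspace of those $(w_1,\dots,w_n)$ for which all $\langle w_i,\xi\rangle$ are real. The entries of $a$ can then be taken self-adjoint. If $\rr D\le n-1$, the entries of $b$ can be taken self-adjoint as well, and then the first component of $b\xi$ takes values in $W$. The same argument gives a contradiction.
\end{pf}

\no\label{villadsen}
Let $(r_t)_{t\ge0}$ and $(d_t)_{t\ge1}$ be sequences of positive integers with $r_0=1$, such that each $m_t:=r_t/r_{t-1}$ is an integer with $m_t\geq 2$. Put $X_t=\C P^{d_1}\times\dots\times\C P^{d_t}$, and let $L_t$ be the hyperplane bundle on $\C P^{d_t}$. Choose points $y_{t,l}\in X_{t-1}$, $1\le l<m_t$, such that for every $s$ the images in $X_s$ of the points $y_{t,l}$ with $t>s$ are dense. One point at each stage is enough to achieve this.

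Starting from $P_0=\C$, define bundles $P_t$ of rank $r_t$ over $X_t$, and maps $\varphi_t:\End(P_{t-1})\to\End(P_t)$, by
\[
P_t=P_{t-1}\oplus\bigoplus_{l=1}^{m_t-1}(P_{t-1})_{y_{t,l}}\otimes L_t,
\qquad
\varphi_t(f)=f\oplus\bigoplus_{l=1}^{m_t-1}f(y_{t,l})\otimes1 .
\]
This is a tower. We call its limit the Villadsen algebra with data $(r_t)$, $(d_t)$.

The limit is a unital infinite-dimensional AH algebra. It is simple: a nonzero $f\in\End(P_s)$ is nonzero at the image of some $y_{t,l}$, so its image in $\End(P_t)$ vanishes nowhere and is full. It has a unique tracial state, because the normalized fibrewise traces of the image of $f$ in $\End(P_t)$ differ by at most $2\|f\|r_s/r_t$.

\no\label{powers}
Let $A$ be the Villadsen algebra with data $(r_t)$, $(d_t)$, and let $k\geq 1$. Then $A^{\otimes k}$ is the limit of the tower with $E_t=P_t^{\boxtimes k}$, $Y_t=(\C P^{d_t})^k$ and $N_t=r_t^k$. Its $t$-th base space has dimension $2k(d_1+\dots+d_t)$.

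\begin{stmt}{Lemma}
In this tower, $e(\bar Q_t^{\oplus n})\ne0$ provided that $k!$ divides $r_t-r_{t-1}$ and
\[
k\,d_t\ge n\,(r_t^k-r_{t-1}^k).
\]
\end{stmt}

\begin{pf}
Put $\mu=r_t-r_{t-1}$. On a fibre, $P_t$ restricts to $\C^{r_{t-1}}\oplus L_t^{\oplus\mu}$. We have
\[
H^*(Y_t)=\Q[x_1,\dots,x_k]/(x_1^{d_t+1},\dots,x_k^{d_t+1}),
\]
where $x_i$ is the Euler class of $L_t$ on the $i$-th factor. Expanding the $k$-fold external tensor product gives
\[
e(\bar Q_t^{\oplus n})=\prod_{\emptyset\ne J\subset\{1,\dots,k\}}\Big(\sum_{i\in J}x_i\Big)^{\nu_J},
\qquad\nu_J:=n\,\mu^{|J|}\,r_{t-1}^{k-|J|}.
\]
As a polynomial, this has nonnegative coefficients. Since $|J|$ divides $\nu_J$, the monomial $\prod_J\prod_{i\in J}x_i^{\nu_J/|J|}$ occurs with a positive coefficient. By symmetry this monomial is $(x_1\cdots x_k)^q$, where
\[
kq=\sum_J\nu_J=n(r_t^k-r_{t-1}^k).
\]
Thus $q\le d_t$, and the monomial is nonzero in $H^*(Y_t)$.
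\end{pf}

\section{The main results}

\no\label{positive}
A unital $C^*$-algebra is ASH if it is the closure of an increasing sequence of subhomogeneous $C^*$-subalgebras, which may be assumed to contain the unit.

\begin{stmt}{Theorem}
Let $A$ and $B$ be simple, unital, infinite-dimensional $C^*$-algebras. Suppose that $A$ has finite stable rank and that $B$ is ASH. Then $A\otimes B$ has stable rank one.
\end{stmt}

\begin{pf}
Let $n=\sr A$, and write $B=\overline{\bigcup_tS_t}$ as above. We first show that, for every $s$ and every nonzero $b\in(S_s)_+$, the element $1\otimes b$ is ample in $A\otimes B$.

The least dimension of an irreducible representation of $S_t$ tends to infinity with $t$. To see this, fix $N$. The standard polynomial of degree $2N$ vanishes on $M_N$, but not on $B$. By simplicity, $1$ is a finite sum of two-sided multiples of its values. Approximating the elements involved from within $S_t$, we see that, for large $t$, its values on $S_t$ generate $S_t$ as an ideal. Then $S_t$ has no irreducible representation of dimension at most $N$.

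Again by simplicity, there is $L$ such that, for all large $t$, some sum $\sum_{i=1}^Lv_i^*bv_i$ with $v_i\in S_t$ is invertible. Then $L\cdot\rank\pi(b)\ge\dim\pi$ for every irreducible representation $\pi$ of $S_t$. Consequently, $\rank\pi(b)\geq n$ for all such $\pi$ once $t$ is large. By Lemma \ref{subhom}, $1\otimes b$ is ample in $A\otimes S_t$ for all large $t$, and hence in $A\otimes B$.

Now let $0\ne e\in(A\otimes B)_+$. By \ref{cuntz}(iii), $a\otimes b_0\precsim e$ for some nonzero $a\in A_+$ and $b_0\in B_+$. Choose $m$ with $1_A\precsim a^{\oplus m}$. By \ref{cuntz}(ii) there is a nonzero $b_1\in B_+$ with $b_1^{\oplus m}\precsim b_0$. By \ref{cuntz}(i) there are $s$ and a nonzero $b_2\in(S_s)_+$ with $b_2\precsim b_1$. Then
\[
1\otimes b_2\precsim(a\otimes b_1)^{\oplus m}\precsim a\otimes b_0\precsim e .
\]
For small $\varepsilon>0$, the element $(1\otimes b_2-\varepsilon)_+=1\otimes(b_2-\varepsilon)_+$ is ample by the first part of the proof. Lemma \ref{ample} shows that $e$ is ample.

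The minimal tensor product of simple $C^*$-algebras is simple, so Proposition \ref{criterion} applies and gives $\sr(A\otimes B)=1$.
\end{pf}

\no\label{examples}
\begin{stmt}{Theorem}
In each of the following cases there is a simple, unital, infinite-dimensional AH algebra $A$ with a unique tracial state and with the stated properties.
\begin{itemize}
\item[(i)] Given integers $k\ge1$ and $r\ge2$, we have $\sr(A^{\otimes k})=r$.
\item[(ii)] Given an integer $k\ge1$, we have $\sr(A^{\otimes k})=\rr(A^{\otimes k})=\infty$ and $\sr(A^{\otimes(k+1)})=1$.
\item[(iii)] We have $\sr(A^{\otimes k})=\rr(A^{\otimes k})=\infty$ for all $k\ge1$.
\end{itemize}
\end{stmt}

\begin{pf}
In each case $A$ is a Villadsen algebra as in \ref{villadsen}, and we only have to specify its data.

(i) Put $n=r-1$ and $r_t=(2\cdot k!)^t$. Define the integers $d_t$ by
\[
kd_1=nr_1^k,\qquad kd_t=n(r_t^k-r_{t-1}^k)\quad(t\ge2).
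\]
For every $t\geq 1$, the $t$-th base space of the tower for $A^{\otimes k}$ has dimension exactly $2nr_t^k$. By Lemma \ref{powers}, $e(\bar Q_t^{\oplus n})\ne0$ for $t\ge2$. Both parts of Lemma \ref{bounds} apply, so $\sr(A^{\otimes k})=n+1$.

(ii) Take $r_t=(2\cdot k!)^t$ and $d_t=t\,r_t^k$. For each $n$, Lemma \ref{powers} shows that the tower for $A^{\otimes k}$ satisfies the hypotheses of Lemma \ref{bounds}(ii) with $s=n$. Hence both ranks of $A^{\otimes k}$ are infinite.

In the tower for $A^{\otimes(k+1)}$, the ratio of dimension to rank at stage $t$ is at most $2(k+1)t^2/r_t$, which tends to zero. A simple unital ASH algebra with slow dimension growth is $\Zh$-stable (\cite{T2}, \cite{W}), and a simple, unital, finite, $\Zh$-stable $C^*$-algebra has stable rank one (\cite{R4}, Theorem 6.7). Thus $\sr(A^{\otimes(k+1)})=1$.

(iii) Take $r_t=(t+1)!$ and $d_t=t\,r_t^t$. Given $k$ and $n$, put $s=\max\{k,n\}$. For $t\ge s$, the number $r_t-r_{t-1}=t\cdot t!$ is divisible by $k!$, and $d_t\ge nr_t^k$. Lemmas \ref{powers} and \ref{bounds}(ii) give $\sr(A^{\otimes k})\geq n+1$ and $\rr(A^{\otimes k})\ge n$.
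\end{pf}

\section{The range of the stable rank}

We close by combining the two theorems. Throughout this section, stable ranks take values in $\{1,2,\dots,\infty\}$.

\no
\begin{stmt}{Corollary}
There are simple, unital, infinite-dimensional ASH algebras $A$ and $B$ with
\[
\sr A=a,\qquad\sr B=b,\qquad\sr(A\otimes B)=c
\]
if and only if $c=1$ or $a=b=\infty$. In these cases, $A$ and $B$ can be chosen to be AH algebras with unique tracial states.
\end{stmt}

\begin{pf}
The condition is necessary by Theorem \ref{positive}.

Every value of the stable rank is attained by an algebra of the required kind: use a UHF algebra, or Theorem \ref{examples} with $k=1$. If $a$ or $b$ is finite, any two such algebras will do, by Theorem \ref{positive}.

For $a=b=\infty$ we take $A=B$. If $c=1$, use \ref{examples}(ii) with $k=1$. If $c=\infty$, use \ref{examples}(iii). If $2\le c<\infty$, use \ref{examples}(i) with $k=2$; then $\sr A=\infty$ by Theorem \ref{positive}.
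\end{pf}

\no
\begin{stmt}{Corollary}
A sequence $(s_k)_{k\geq 1}$ is of the form $(\sr(A^{\otimes k}))_{k\geq 1}$ for some simple, unital, infinite-dimensional ASH algebra $A$ if and only if every term which follows a finite term is equal to $1$.
\end{stmt}

\begin{pf}
Necessity follows from Theorem \ref{positive}, since $A^{\otimes l}=A^{\otimes k}\otimes A^{\otimes(l-k)}$ for $l>k$.

A sequence satisfying the condition is either constantly $\infty$, or of the form $(\infty,\dots,\infty,r,1,1,\dots)$ with $r$ finite. The former is realized by \ref{examples}(iii). The latter is realized by \ref{examples}(i) if $r\ge2$, and by \ref{examples}(ii) or a UHF algebra if $r=1$. In each case, the terms not specified in Theorem \ref{examples} are forced by the necessity already shown.
\end{pf}

\no
The infinite tensor power of a unital ASH algebra without characters is $\Zh$-stable (\cite{DT}). In particular, the infinite tensor power of the algebra in \ref{examples}(iii) has stable rank one. If the factors are allowed to vary, even infinitely many of them impose no restriction.

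\begin{stmt}{Corollary}
For every $r\in\{1,2,\dots,\infty\}$ there are simple, unital, infinite-dimensional AH algebras $A_1,A_2,\dots$ such that $\bigotimes_{i=1}^\infty A_i$ has stable rank $r$.
\end{stmt}

\begin{pf}
For $r=1$, take UHF algebras. Otherwise, choose a sequence $(i(t))_{t\ge1}$ in which every positive integer occurs infinitely often, and let $(d_t)_{t\geq 1}$ be positive integers to be specified. Let $A_i$ be the Villadsen algebra with ranks $1,2,4,\dots$ and with dimensions $(d_t)_{i(t)=i}$.

Advance the factor $A_{i(t)}$ by one stage at time $t$, leaving the other factors unchanged. This presents $\bigotimes_iA_i$ as the limit of a tower in which $Y_t=\C P^{d_t}$, $N_t=2^t$, and $\bar Q_t$ is the sum of $2^{t-1}$ copies of the hyperplane bundle. Hence $e(\bar Q_t^{\oplus n})\ne0$ whenever $d_t\ge n2^{t-1}$.

If $r=n+1$ is finite, take $d_1=2n$ and $d_t=n2^{t-1}$ for $t\ge2$; then $\dim X_t=2nN_t$ for all $t\geq 1$. If $r=\infty$, take $d_t=t2^t$. In both cases the assertion follows from Lemma \ref{bounds}.
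\end{pf}

\no
Theorem \ref{positive} needs some hypothesis on $B$, by the non-nuclear examples mentioned in the introduction. We do not know whether it is enough to assume that $B$ is nuclear and stably finite.

\end{document}
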